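\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\SS{\mathbb{S}}
\def\BB{\mathbb{B}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\F{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Borsuk's problem and bodies of constant width]
{Exponential improvements of Schramm's bounds\\ for Borsuk's problem\\ and for bodies of constant width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
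In this paper, we show that the base $\sqrt{3/2}=1.2247\ldots$ in Schramm's 1988 upper bound for Borsuk's partition problem can be lowered. Every bounded subset of $\RR^n$ of positive diameter splits into $O(1.1781^n)$ parts of smaller diameter, and as many directions suffice to illuminate any body of constant width. We also raise the asymptotic lower bound for the volume radius of bodies of constant width $2$ from $\sqrt3-1=0.732\ldots$ to $0.858$. All three results come from one Gaussian inequality for sets of given diameter, which we deduce from the fact that a certain self-adjoint operator has a single positive eigenvalue.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq 2$. The \emph{Borsuk number} $b(n)$ is the least integer such that every set of diameter $1$ in $\RR^n$ can be partitioned into $b(n)$ sets of diameter less than $1$. A convex body $K\subset\RR^n$ has \emph{constant width} $d$ if any two distinct parallel supporting hyperplanes of $K$ are at distance $d$. A direction $u\in\SS^{n-1}$ \emph{illuminates} $x\in\partial K$ if $x+tu\in\operatorname{int}K$ for some $t>0$. We write $I(n)$ for the least integer such that the boundary of each body of constant width in $\RR^n$ is illuminated by some set of $I(n)$ directions, and we put
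\[
r_n\coloneqq\inf\Big\{\big(|K|/|\BB^n|\big)^{1/n}\ \Big|\ K\subset\RR^n \text{ has constant width } 2\Big\},
\]
where $|\cdot|$ is the volume and $\BB^n$ is the unit ball. In 1988, Schramm \cite{Sch1,Sch2} proved that
\begin{equation}\label{schramm}
b(n)\le I(n)\le\Big(\sqrt{3/2}+o(1)\Big)^n,\qquad r_n\ge\sqrt{3+\tfrac{2}{n+1}}-1 .
\end{equation}
As far as we know, neither exponential rate has been improved since. This leaves the following question, for whose background we refer to Kalai's survey \cite{Kalai}.

\medskip
\noindent{\bf Problem.} {\it Can the base $\sqrt{3/2}$ in the upper bound for $b(n)$, or even for $I(n)$, be replaced by a smaller constant? Is $\liminf_{n\to\infty} r_n$ larger than $\sqrt3-1$?}
\medskip

Borsuk \cite{Borsuk} asked whether $b(n)=n+1$. Kahn and Kalai \cite{KK} disproved this by showing that $b(n)\geq 1.2^{\sqrt n}$ for large $n$. Bourgain and Lindenstrauss \cite{BL} gave a second proof of the upper bound for $b(n)$, by covering a set with balls of the same diameter, and arrived at the same base $\sqrt{3/2}$. More recent progress has concerned examples. Arman, Bondarenko and Prymak \cite{ABP} showed that $I(n)$ does grow exponentially. Together with Nazarov and Radchenko \cite{ABNPR}, they proved that $r_n\le 0.9$ for large $n$, which answered a question of Schramm. For recent work on minimizing the volume in a fixed dimension, see \cite{Bogosel,DZ}. Our aim is to answer both parts of the Problem affirmatively.

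Two classical facts constrain a set of diameter $d$. By Jung's theorem it lies in a ball of radius $d/\sqrt2$, and its mean width is at most $d$. The constants in \eqref{schramm} are what one gets by allowing both estimates to be sharp at once. We replace them with a single inequality, which sees the circumradius for large sets and the mean width for small ones. For a nonempty compact set $X\subset\RR^n$, let
\[
\rho_X(x)\coloneqq\max_{y\in X}|x-y| ,
\]
and for $c\in(0,1)$, let
\begin{equation}\label{Lambda}
\Lambda(c)\coloneqq\left(\frac1{\log(1/c)}+\frac1{\sqrt{2\,(\log(1/c)-1+c)}}\right)^{-1}.
\end{equation}

\begin{thm}\label{thm1}
Let $X\subset\RR^n$ be a nonempty compact set of diameter at most $d$. Then for every $c\in(0,1)$,
\begin{equation}\label{main}
\frac1{(2\pi)^{n/2}}\int_{\RR^n}e^{-\rho_X(x)^2/2}\,dx\ \ge\ \exp\left(-\frac{d^2}{4(1-c)}-\frac n2\,\Lambda(c)\right).
\end{equation}
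\end{thm}

Taking $c$ close to $1/2$, we settle the first part of the Problem.

\begin{thm}\label{thm2}
There is an absolute constant $C$ such that for all $n\ge2$,
\[
\max\{b(n),I(n)\}\le C\,n^2\log n\cdot\alpha^n,\qquad\text{where }\ \alpha\coloneqq e^{\Lambda(1/2)/2}=1.1780\ldots
\]
\end{thm}

The choice $c=1/5$ settles the second part.

\begin{thm}\label{thm3}
Every body $K\subset\RR^n$ of constant width $2$ satisfies
\[
|K|\ge\frac{\beta^n}{3\sqrt{n+2}}\,|\BB^n|,\qquad\text{where }\ \beta\coloneqq\Big(\tfrac32\,e^{-\Lambda(1/5)}\Big)^{1/2}=0.8585\ldots
\]
\end{thm}

Together with \cite{ABNPR}, this gives $0.858\le r_n\le0.9$ for large $n$. We do not determine the exact rates, and we do not decide whether $b(n)$ grows exponentially. However, in the estimate for polar sets on which Theorem \ref{thm2} rests, $\alpha$ cannot be replaced by any number below $4-2\sqrt2=1.1715\ldots$, see Remark \ref{rem-sharp}.

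The proof of Theorem \ref{thm1} resembles the spectral approach to the Alexandrov--Fenchel inequality. That approach goes back to Hilbert, was developed by Shenfeld and van Handel \cite{SvH}, and was carried over to capillary convex bodies by Mei, Wang, Weng and Xia \cite{MWWX}. In \cite{MWWX}, the relevant part of the boundary of a convex body is parametrized over a fixed space by its normals, and the geometric inequality follows once a self-adjoint operator on that space is shown to have a one-dimensional positive eigenspace. Our proof has two similar steps, but with a different space and operator, and we do not use the Alexandrov--Fenchel inequality itself. Our parameter space is Wiener space. Since the diameter is a condition on pairs of points, our operator compares two negatively correlated parameters. Its model is the Mehler operator with correlation $-\sqrt c$, minus $c$ times the identity. This has the eigenvalues $(-\sqrt c)^k-c$ for $k\ge0$, and only the first of them is positive.

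Several ingredients are borrowed. Bounding a Gaussian integral from below by means of a drift is the easy half of the variational formula of Bou\'e--Dupuis \cite{BD} and Borell \cite{Borell}, and a dual formulation in terms of martingales appears, for spin glasses, in the work of Mourrat \cite{Mourrat}. Testing a condition on pairs against an orthogonal expansion is in the spirit of Delsarte's method \cite{DGS}. The passage from polar sets to illumination by random directions is due to Schramm \cite{Sch1}.

\medskip

\textbf{Outline}: Section \ref{sec2} constructs the parametrization and studies the spectrum of the operator. Section \ref{sec3} proves a functional form of Theorem \ref{thm1} and derives the three theorems from it.

\section{Convex sets over Wiener space and a quadratic form}\label{sec2}

Let $(B_t)_{0\le t\le1}$ be a standard Brownian motion in $\RR^n$, let $(\F_t)$ be its augmented filtration, and let $L^2=L^2(\Omega,\F_1,\PP)$. For a scalar or vector valued random variable $Y$ in $L^2$, we denote by $Y_t$ the continuous version of the martingale $\EE[Y\,|\,\F_t]$. The standard Gaussian measure on $\RR^n$ is denoted by $\gamma$.

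\subsection{Parametrization by normals}

For a nonempty compact set $D\subset\RR^n\times\RR$, put
\begin{equation}\label{fD}
f_D(x)\coloneqq\min_{(y,a)\in D}\big(\<x,y\>-a\big),\qquad x\in\RR^n.
\end{equation}
Thus $-f_D(x)$ is the support function of $D$ at $(-x,1)$. It is unchanged when $D$ is replaced by its convex hull, and it involves only normals in the upper hemisphere. The next proposition parametrizes the corresponding part of the boundary over $\Omega$.

\begin{prop}\label{prop-param}
Let $D\subset\RR^n\times\RR$ be nonempty, compact and convex. There is an $\F_1$-measurable random point $(Y,a)$ of $D$ with the following properties.
\begin{enumerate}
\item With $Z\coloneqq B_1+\int_0^1Y_t\,dt$, we have $f_D(Z)=\<Z,Y\>-a$ almost surely. In other words, $(-Z,1)$ is an outer normal of $D$ at $(Y,a)$.
\item We have
\begin{equation}\label{lower}
\log\int_{\RR^n}e^{f_D}\,d\gamma\ \ge\ J(Y,a)\coloneqq\EE\<B_1,Y\>-\EE a+\frac12\int_0^1\EE|Y_t|^2\,dt .
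\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
The $D$-valued random variables form a closed, bounded and convex subset of $L^2(\Omega;\RR^{n+1})$, on which $J$ is convex and continuous. Hence $J$ has a minimizer $(Y,a)$ in this set. Let $(Y',a')$ be another $D$-valued random variable. We differentiate $J$ along the segment from $(Y,a)$ to $(Y',a')$ and use $\EE\<Y_t,Y_t'-Y_t\>=\EE\<Y_t,Y'-Y\>$. This gives
\[
\EE\big[\<Z,Y\>-a\big]\le\EE\big[\<Z,Y'\>-a'\big].
\]
Fix a finite $\varepsilon$-net of $D$, and let $(Y',a')$ be the first point of the net at which $\<Z,y'\>-a'$ is smallest. The right-hand side is then at most $\EE f_D(Z)+\varepsilon(\EE|Z|+1)$. Letting $\varepsilon\to0$, we get $\EE[\<Z,Y\>-a]\le\EE f_D(Z)$. Since $\<Z,Y\>-a\ge f_D(Z)$ pointwise, (1) follows.

The process $Y_t$ is bounded. By Girsanov's theorem \cite[Chapter VIII]{RY}, the vector $Z$ has law $\gamma$ under the probability measure with density $\exp(-\int_0^1\<Y_t,dB_t\>-\frac12\int_0^1|Y_t|^2dt)$. Jensen's inequality now yields
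\begin{align*}
\log\int_{\RR^n} e^{f_D}d\gamma&=\log\EE\exp\Big(f_D(Z)-\int_0^1\<Y_t,dB_t\>-\frac12\int_0^1|Y_t|^2dt\Big)\\
&\ge\EE f_D(Z)-\frac12\int_0^1\EE|Y_t|^2dt .
\end{align*}
By (1), $\EE f_D(Z)=\EE\<B_1,Y\>-\EE a+\int_0^1\EE|Y_t|^2dt$. This proves (2).
\end{proof}

\subsection{A quadratic form with one positive eigenvalue}

We need three standard facts, see \cite[Chapter V]{RY} and \cite[Chapters 2--4]{Janson}. A \emph{Hermite polynomial of order $k$} means a polynomial on $\RR^n$ of degree at most $k$ that is orthogonal in $L^2(\gamma)$ to all polynomials of degree less than $k$. A pair $(G,G')$ is \emph{$s$-correlated} if it is jointly Gaussian, both vectors have law $\gamma$, and $\EE[G_iG_j']=s\delta_{ij}$.

\begin{enumerate}
\item[(F1)] Every scalar $\xi\in L^2$ can be written as $\EE\xi+\int_0^1\<v_t,dB_t\>$ with $v$ predictable. If $\xi'$ has the integrand $v'$, then $\operatorname{Cov}(\xi_t,\xi'_t)=\int_0^t\EE\<v_s,v'_s\>ds$.
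\item[(F2)] $L^2$ is the orthogonal sum of the Wiener chaoses $\cH_k$, $k\ge0$, where $\cH_0$ consists of the constants. Conditional expectation given $\F_t$, or given $B_1$, maps each $\cH_k$ into itself. The functions of $B_1$ in $\cH_k$ are the variables $p(B_1)$ with $p$ a Hermite polynomial of order $k$.
\item[(F3)] If $(G,G')$ is $s$-correlated with $|s|\le1$, and $p,q$ are Hermite polynomials of orders $k,l$, then $\EE[p(G)q(G')]=\delta_{kl}\,s^k\int pq\,d\gamma$.
\end{enumerate}

Fix $c\in(0,1)$. We define a weight $m$ on $[0,1]$, numbers $m_k$ for $k\ge1$, and a number $\tau$ by
\begin{equation}\label{mk}
m(t)\coloneqq1-(1-c)t,\qquad \frac1{m_k}\coloneqq\int_0^1\frac{k\,t^{k-1}}{m(t)}\,dt,\qquad\tau\coloneqq\sqrt{m_2}.
\end{equation}
Since $c\le m\le1$, we have $0<\tau\le1$.

\begin{lem}\label{lem-mk}
We have $m_1+\tau=(1-c)/\Lambda(c)$, and $(-\tau)^k\le m_k$ for all $k\ge2$.
\end{lem}

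\begin{proof}
Direct integration gives
\[
\frac1{m_1}=\frac{\log(1/c)}{1-c},\qquad\frac1{m_2}=\frac{2(\log(1/c)-1+c)}{(1-c)^2},
\]
and the first claim follows. The second is trivial for odd $k$. Let $k=2j$, and let $U_1,\dots,U_k$ be independent and uniform on $[0,1]$. Their maximum has density $kt^{k-1}$. Since $1/m\ge1$,
\[
\frac1{m_k}=\EE\,\frac1{m(\max_iU_i)}\le\EE\prod_{i=1}^j\frac1{m(\max\{U_{2i-1},U_{2i}\})}=\frac1{m_2^{\,j}}=\frac1{\tau^k}.\qedhere
\]
\end{proof}

\begin{defn}
For a scalar $\xi\in L^2$, define $u_\xi\in L^2(\gamma)$ by $u_\xi(B_1)=\EE[\xi\,|\,B_1]$. With a $(-\tau)$-correlated pair $(G,G')$, set
\begin{equation}\label{Q}
Q(\xi)\coloneqq\EE\big[u_\xi(G)u_\xi(G')\big]-c\,\EE\xi^2-(1-c)\int_0^1\Var(\xi_t)\,dt .
\end{equation}
We denote by $\mathcal A$ the bounded self-adjoint operator on $L^2$ with $Q(\xi)=\EE[\xi\,\mathcal A\xi]$.
\end{defn}

\begin{prop}\label{prop-spec}
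The constants are eigenfunctions of $\mathcal A$ with eigenvalue $1-c$, and $\mathcal A\le0$ on their orthogonal complement. More precisely, every $\xi\in L^2$ satisfies
\begin{equation}\label{spec}
Q(\xi)\le(1-c)\left((\EE\xi)^2-\frac{|\EE[\xi B_1]|^2}{\Lambda(c)}\right).
\end{equation}
\end{prop}

\begin{proof}
By (F2) and (F3), distinct chaoses are orthogonal for each of the three terms in \eqref{Q}. Hence $\mathcal A$ preserves each $\cH_k$, and $Q(\xi)$ is the sum of the values of $Q$ on the chaos components of $\xi$. Moreover, $\EE\xi$ depends only on the component in $\cH_0$, and $\EE[\xi B_1]$ only on the component in $\cH_1$. It is therefore enough to treat $\xi\in\cH_k$. For $k=0$, we have $Q(\xi)=(1-c)\xi^2$.

Let $k\ge1$. Then $p\coloneqq u_\xi$ is a Hermite polynomial of order $k$, and we write $\|p\|$ for its norm in $L^2(\gamma)$. Let $v$ and $w$ be the integrands of $\xi$ and $\eta\coloneqq p(B_1)$ in (F1). Since $c+(1-c)(1-t)=m(t)$, we get from (F1), (F3) and Fubini's theorem that
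\begin{equation}\label{Qk}
Q(\xi)=(-\tau)^k\|p\|^2-\int_0^1m(t)\,\EE|v_t|^2dt .
\end{equation}
The endpoints of two independent continuations of $B$ after time $t$ form a $t$-correlated pair. So (F3) gives $\EE\eta_t^2=t^k\|p\|^2$, and hence $\EE|w_t|^2=kt^{k-1}\|p\|^2$ for almost every $t$. By the Cauchy--Schwarz inequality,
\[
\|p\|^2=\EE[\xi\eta]=\int_0^1\EE\<v_t,w_t\>dt\le\left(\int_0^1m(t)\,\EE|v_t|^2dt\right)^{1/2}\frac{\|p\|}{\sqrt{m_k}} .
\]
Inserting this into \eqref{Qk}, we find
\[
Q(\xi)\le\big((-\tau)^k-m_k\big)\|p\|^2 .
\]
For $k\ge2$ this is nonpositive by Lemma \ref{lem-mk}. For $k=1$ we have $p(x)=\<\EE[\xi B_1],x\>$, so $\|p\|=|\EE[\xi B_1]|$, and the same lemma gives \eqref{spec}.
\end{proof}

\section{The Gaussian inequality for sets of given diameter}\label{sec3}

We first combine Propositions \ref{prop-param} and \ref{prop-spec} into a statement about the functions $f_D$ of \eqref{fD}.

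\begin{thm}\label{thm-funct}
Let $c\in(0,1)$ and $\psi(y,a)\coloneqq(1-c)a+\frac c2|y|^2$. Let $D\subset\RR^n\times\RR$ be a nonempty compact set such that
\begin{equation}\label{pair}
\psi(y,a)+\psi(y',a')\le\<y,y'\>\qquad\text{for all }(y,a),(y',a')\in D .
\end{equation}
Then
\[
\int_{\RR^n}e^{f_D}\,d\gamma\ge e^{-n\Lambda(c)/2}.
\]
\end{thm}

\begin{proof}
Since $\psi$ is convex, \eqref{pair} is a convex condition on either point when the other is fixed. It therefore passes to the convex hull, and we may assume that $D$ is convex. Let $(Y,a)$ be given by Proposition \ref{prop-param}, and write $\Lambda=\Lambda(c)$.

Choose a regular conditional law of $(Y,a)$ given $B_1=x$ that is supported in $D$ for every $x$. Let $u(x)$ and $\bar\psi(x)$ be the means of $Y$ and of $\psi(Y,a)$ under this law. Integrating \eqref{pair} against the product of two such laws, we obtain
\[
\bar\psi(x)+\bar\psi(x')\le\<u(x),u(x')\>\qquad\text{for all }x,x'\in\RR^n .
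\]
We evaluate this at a $(-\tau)$-correlated pair $(G,G')$ and take expectations. Both $G$ and $G'$ have the law of $B_1$, so
\begin{equation}\label{avg}
2(1-c)\,\EE a+c\,\EE|Y|^2\le\EE\<u(G),u(G')\> .
\end{equation}

Let $Y^1,\dots,Y^n$ be the coordinates of $Y$, let $M$ be the matrix with entries $\EE[Y^iB_1^j]$, and let $\|\cdot\|$ be the Hilbert--Schmidt norm. We sum \eqref{spec} over $\xi=Y^1,\dots,Y^n$ and use $\Var(Y^i_t)+(\EE Y^i)^2=\EE (Y_t^i)^2$. This gives
\[
\EE\<u(G),u(G')\>-c\,\EE|Y|^2\le(1-c)\left(\int_0^1\EE|Y_t|^2dt-\frac{\|M\|^2}{\Lambda}\right).
\]
Together with \eqref{avg}, we get
\[
\frac12\int_0^1\EE|Y_t|^2dt-\EE a\ge\frac{\|M\|^2}{2\Lambda}.
\]
Since $\EE\<B_1,Y\>=\tr M$, it follows that
\[
J(Y,a)\ge\tr M+\frac{\|M\|^2}{2\Lambda}=\frac{\|M+\Lambda\,\mathrm{Id}\|^2}{2\Lambda}-\frac{n\Lambda}2\ge-\frac{n\Lambda}2 .
\]
Now apply \eqref{lower}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
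Let
\[
D\coloneqq\Big\{\Big(y,\ \frac{|y|^2}2-\frac{d^2}{4(1-c)}\Big)\ \Big|\ y\in X\Big\}.
\]
On $D$ we have $\psi=|y|^2/2-d^2/4$, so \eqref{pair} says exactly that $|y-y'|\le d$. Moreover,
\[
f_D(x)=\frac{|x|^2}2-\frac{\rho_X(x)^2}2+\frac{d^2}{4(1-c)} .
\]
Hence the conclusion of Theorem \ref{thm-funct} is \eqref{main}.
\end{proof}

We next specialize to subsets of the sphere. Let $\sigma$ be the uniform probability measure on $\SS^{n-1}$. The \emph{polar set} of a closed set $A\subset\SS^{n-1}$ is
\[
A^+\coloneqq\{u\in\SS^{n-1}\,|\,\<u,y\> >0\text{ for all }y\in A\}.
\]

\begin{cor}\label{cor-polar}
Let $c\in(0,1)$, and let $A\subset\SS^{n-1}$ be a closed set with $\<y,y'\>\ge c$ for all $y,y'\in A$. Then
\[
\sigma(A^+)\ge\frac{c^2}{55\,n}\,e^{-n\Lambda(c)/2}.
\]
\end{cor}

\begin{proof}
We may assume that $A$ contains a point $y_0$. Put $f(x)\coloneqq\min_{y\in A}\<x,y\>$. For $\lambda>0$, the set $\lambda A$ has squared diameter at most $2\lambda^2(1-c)$, and $\rho_{\lambda A}(x)^2=|x|^2-2\lambda f(x)+\lambda^2$. So Theorem \ref{thm1} gives
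\begin{equation}\label{laplace}
\int_{\RR^n}e^{\lambda f}d\gamma\ge e^{-n\Lambda(c)/2}\qquad\text{for all }\lambda>0 .
\end{equation}

Let $F(s)\coloneqq\gamma(\{f\ge s\})$. The function $f$ is concave and positively homogeneous, and $f(y_0)\ge c$. Hence $F>0$ on $\RR$. The set $\{f=0\}$ is the boundary of the convex cone $\mathcal C\coloneqq\{f\ge0\}$, so $F(0)=\sigma(A^+)$. Since $\gamma$ is a log-concave measure \cite{Prekopa}, $\log F$ is concave. Let $-\kappa\le0$ be its right derivative at $0$. Then
\begin{equation}\label{tangent}
F(s)\le F(0)\,e^{-\kappa s}\qquad\text{for all }s\in\RR .
\end{equation}

We claim that $\kappa\le R\coloneqq\sqrt n/c$. For $s>0$, the set $\{f\ge s\}$ contains $\mathcal C+z$, where $z=(s/c)y_0$. Since $\mathcal C$ is a cone, the $\gamma$-average of $|x|$ over $\mathcal C$ equals its average over $\RR^n$, which is at most $\sqrt n$. By Jensen's inequality,
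\[
F(s)\ge\int_{\mathcal C}e^{-\<x,z\>-|z|^2/2}d\gamma(x)\ge F(0)\exp\Big(-Rs-\frac{s^2}{2c^2}\Big).
\]
The claim follows on letting $s\to0$.

Now set $S\coloneqq5R$ and $\lambda\coloneqq\kappa+1/S$. As $R\ge1$, we have $\lambda\le2R$. By \eqref{tangent},
\[
\int_{\{f\le S\}}e^{\lambda f}d\gamma\le\int_{-\infty}^S\lambda e^{\lambda s}F(s)\,ds\le e\lambda S\,F(0)\le10eR^2F(0).
\]
On $\{f>S\}$ we have $\lambda f\le\lambda S+S(\<x,y_0\>-S)$, and therefore
\[
\int_{\{f>S\}}e^{\lambda f}d\gamma\le e^{\lambda S-S^2/2}\le e^{-5R^2/2}\le\frac12e^{-n\Lambda(c)/2}.
\]
The last step uses $n\Lambda(c)\le n\log(1/c)\le R^2$. Comparing these two estimates with \eqref{laplace}, we get $20eR^2F(0)\ge e^{-n\Lambda(c)/2}$. Since $20e<55$, the corollary is proved.
\end{proof}

\begin{rem}\label{rem-sharp}
For $c=1/2$, the base $\alpha=1.1780\ldots$ in Corollary \ref{cor-polar} is close to optimal. To see this we use the positive orthant, which also underlies the construction in \cite{ABNPR}. Let $A$ consist of the vectors $(v,1)/\sqrt2$, where $v\in\SS^{n-2}$ has nonnegative coordinates. For $x\in\RR^{n-1}$, let $x_-$ be the vector of the negative parts of its coordinates. If $(x,s)$ has positive inner product with all of $A$ and $x_-\ne0$, then $s>|x_-|$. The Gaussian tail bound gives
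\[
\sigma(A^+)\le\int_{\RR^{n-1}}e^{-|x_-|^2/2}\,\frac{e^{-|x|^2/2}\,dx}{(2\pi)^{(n-1)/2}}=\Big(\frac{1+2^{-1/2}}2\Big)^{n-1}=(4-2\sqrt2)^{-(n-1)} .
\]
\end{rem}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
Let $X\subset\RR^n$ have diameter $1$. Passing to the closure, we may assume that $X$ is compact. Put $\varepsilon\coloneqq1/(12n)$. Since $X$ lies in a unit ball, a maximal $(\varepsilon/2)$-separated subset of $X$ has at most $(1+4/\varepsilon)^n$ points. Hence $X$ is a union of $N\le(1+48n)^n$ compact sets $X_j$ of diameter at most $\varepsilon$. Define the closed, possibly empty, sets
\[
A_j\coloneqq\Big\{\frac{x-y}{|x-y|}\ \Big|\ x\in X_j,\ y\in X,\ |x-y|\ge1-\varepsilon\Big\}.
\]
If $z=x-y$ and $z'=x'-y'$ occur in the definition of $A_j$, then $|z-z'|\le1+\varepsilon$, and so
\[
\<z,z'\>\ge(1-\varepsilon)^2-\frac{(1+\varepsilon)^2}2\ge\frac12-\frac1{4n}\eqqcolon c .
\]
As $|z|,|z'|\le1$, the same bound holds for the normalized vectors. The function $\Lambda$ is smooth on $[1/4,1/2]$, so $n\Lambda(c)=n\Lambda(1/2)+O(1)$. By Corollary \ref{cor-polar}, there is an absolute constant $C_0$ such that
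\[
\sigma(A_j^+)\ge q\coloneqq\frac{\alpha^{-n}}{C_0\,n}\qquad\text{for all }j .
\]
Choose $k\coloneqq\lfloor q^{-1}\log N\rfloor+1$ independent directions with law $\sigma$. The probability that some $A_j^+$ contains none of them is at most $Ne^{-qk}<1$. Thus there are directions $u_1,\dots,u_k$, with $k\le Cn^2\log n\cdot\alpha^n$, such that each $x\in X$ has an index $i(x)$ with
\begin{equation}\label{colour}
\<u_{i(x)},x-y\> >0\qquad\text{for all }y\in X\text{ with }|x-y|\ge1-\varepsilon .
\end{equation}

Suppose that $i(x)=i(y)$ and $|x-y|\ge1-\varepsilon$. Then \eqref{colour} at $x$ contradicts \eqref{colour} at $y$. So the level sets of $i$ partition $X$ into at most $k$ parts of diameter at most $1-\varepsilon$. This proves the bound for $b(n)$.

Finally, let $X$ be a body of constant width $1$, so that its diameter is $1$. Let $\nu$ be an outer unit normal at $x\in\partial X$. There is $y\in X$ with $\<x-y,\nu\>=1$, and $|x-y|\le1$ forces $x-y=\nu$. By \eqref{colour}, $\<u_{i(x)},\nu\> >0$ for every such $\nu$. If the ray $\{x-tu_{i(x)}\,|\,t\ge0\}$ missed $\operatorname{int}X$, a separating hyperplane would provide an outer unit normal $\nu$ at $x$ with $\<u_{i(x)},\nu\>\le0$. Hence $-u_{i(x)}$ illuminates $x$, and the bound for $I(n)$ follows.
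\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm3}}]
Since $K$ has diameter $2$, we have $\rho_K\le2$ on $K$ and $\rho_K<2$ on its interior. If $x\notin K$, then $x$ lies strictly beyond some supporting hyperplane, so its distance from the opposite supporting hyperplane exceeds $2$. Thus $K=\{\rho_K\le2\}$.

Let $V(s)\coloneqq|\{\rho_K^2/2\le s\}|$. The function $\rho_K^2$ is convex, so $V$ is log-concave by the Brunn--Minkowski inequality. It is also nondecreasing and positive near $s=2$, and $V(2)=|K|$. Hence there is $\kappa\ge0$ with $V(s)\le|K|e^{\kappa(s-2)}$ for all $s$. With $\lambda\coloneqq\kappa+1$, we obtain
\[
\int_{\RR^n}e^{-\lambda\rho_K^2/2}dx=\lambda\int_0^\infty e^{-\lambda s}V(s)\,ds\le\lambda\,e^{2-2\lambda}\,|K| .
\]
On the other hand, Theorem \ref{thm1} for $X=\sqrt\lambda\,K$, $d^2=4\lambda$ and $c=1/5$ gives
\[
\int_{\RR^n}e^{-\lambda\rho_K^2/2}dx\ge\Big(\frac{2\pi}\lambda\Big)^{n/2}\exp\Big(-\frac{5\lambda}4-\frac n2\Lambda(1/5)\Big).
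\]
Put $k\coloneqq n/2+1$. The minimum of $\lambda^{-k}e^{3\lambda/4}$ over $\lambda>0$ is $(3e/(4k))^k$, so the last two inequalities imply
\[
|K|\ge e^{-2}(2\pi)^{n/2}e^{-n\Lambda(1/5)/2}\Big(\frac{3e}{4k}\Big)^k .
\]
We divide by $|\BB^n|=\pi^{n/2}/\Gamma(k)$ and use Stirling's bound $\Gamma(k)\ge\sqrt{2\pi/k}\,(k/e)^k$. The result is
\[
\frac{|K|}{|\BB^n|}\ge\frac3{4e^2}\sqrt{\frac{4\pi}{n+2}}\ \Big(\frac32e^{-\Lambda(1/5)}\Big)^{n/2}\ge\frac{\beta^n}{3\sqrt{n+2}} .\qedhere
\]
\end{proof}

\end{document}
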